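\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}

\title{Moduli spaces of $F$-crystals}
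\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the isomorphism classes of $F$-crystals with a given Newton polygon are the geometric points of a projective variety over $\F_p$. For every isoclinic Newton polygon we compute the cohomology of this variety in all degrees: it is even, of Tate type, and enumerated by rational Dyck paths. With coefficients in Satake sheaves the Betti numbers are sums of weight multiplicities, which extends the Chen--Zhu formula for $\GL_r$ from the top degree to all degrees. We also count the isomorphism classes with arbitrary Hodge and Newton polygons over every finite field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notations}
Let $p$ be a prime and let $k$ be an algebraic closure of $\F_p$. Let $\sigma$ be the Frobenius of the ring of Witt vectors $W(k)$, and put $B(k)=W(k)[1/p]$. An $F$-crystal $\mathcal M=(M,\varphi)$ consists of a finite free $W(k)$-module and an injective $\sigma$-linear endomorphism of it; the same definition applies over every algebraically closed field $k'\supset k$. We write $r$ for the rank of $M$ and $e$ for the length of $M/\varphi M$. The Hodge slopes $\mu=(\mu_1\geq\dots\geq\mu_r)$ and the Newton slopes $\nu=(\nu_1\geq\dots\geq\nu_r)$ are listed in decreasing order, and both have sum $e$. We compare Hodge slopes in the dominance order. We call $\nu$ \emph{isoclinic} if all $\nu_j$ are equal.

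For $\lambda\in\Z_{\geq0}^r$, put $n(\lambda)=\sum_j(j-1)\lambda_j$. Let $K_{\mu\lambda}$ be the multiplicity of the weight $\lambda$ in the irreducible complex representation $V_\mu$ of $\GL_r$. Let $P_\mu(x;t)$ be the Hall--Littlewood polynomial in $r$ variables, and let $[x^\lambda]f$ be the coefficient of $x^\lambda$ in $f$. Let $\Lambda_\nu$ be the set of all $\lambda\in\Z_{\geq0}^r$ such that
\begin{equation}\label{eq:Lambda}
\lambda_1+\dots+\lambda_j\geq\nu_1+\dots+\nu_j\qquad(1\leq j\leq r),
\end{equation}
with equality whenever $j=r$ or $\nu_j>\nu_{j+1}$. For isoclinic $\nu$, this is the set of Dyck paths in an $r\times e$ rectangle.

A \emph{variety} is the perfection of a separated scheme of finite type over $\F_p$ or $k$. Put $\kappa=\prod_{i=1}^r(p^i-1)$ and fix a prime $l\nmid p\kappa$. Cohomology means $l$-adic \'etale cohomology over $k$.

\subsection{Aim and scope}
The Newton slopes classify $F$-crystals up to isogeny. The classification up to isomorphism, begun by Manin \cite{Manin}, involves continuous parameters. Vasiu \cite{VasiuCBP} showed that an $F$-crystal is determined by its truncation modulo a finite power of $p$. Xiao \cite{Xiao}, extending the case of $p$-divisible groups treated in \cite{LNV}, showed that for a non-ordinary $F$-crystal the least such exponent is the level torsion. These results tell us how to recognize one isomorphism class. Our aim is to describe the space of all isomorphism classes.

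The set of classes with slopes $(\mu,\nu)$ is the quotient of an affine Deligne--Lusztig variety $X_\mu(b)$ by the group $J$ of self-quasi-isogenies. The dimension of $X_\mu(b)$ is known \cite{GHKR,ViehmannDim,Zhu}. The number of $J$-orbits of its top-dimensional components is a weight multiplicity; this was conjectured by Chen and Zhu and proved by Nie \cite{Nie} and by Zhou and Zhu \cite{ZhouZhu}. Both results concern the cohomology of top degree. Explicit descriptions of the whole space are available in special cases, such as those of \cite{GHN}, and for $p$-divisible groups that are simple up to isogeny. In the latter case Viehmann, building on \cite{dJO}, proved the following.

\begin{theorem}[{\cite[Theorem C]{Viehmann}}]\label{thm:viehmann}
Consider the reduced Rapoport--Zink space of a bi-infinitesimal $p$-divisible group whose isocrystal is simple. Its connected components have no cohomology of odd degree, and their $H^{2i}$ is a successive extension of copies of $\Q_l(-i)$.
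\end{theorem}

In Theorem \ref{thm:viehmann} the group $J$ is compact modulo its center. In general it is not, and connected components of $X_\mu(b)$ can have infinitely many irreducible components. This already happens for supersingular $p$-divisible groups of dimension $2$. We show that after passing to isomorphism classes there is a complete answer for all isoclinic $F$-crystals, whatever their Hodge slopes.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\nu$ be the Newton slopes of an $F$-crystal, and let $\mu$ be a partition of $e$ with at most $r$ parts.
\begin{enumerate}[(a)]
\item There is a projective variety $\bM_\nu$ over $\F_p$ whose points over every algebraically closed field $k'\supset k$ are the isomorphism classes of $F$-crystals over $k'$ with Newton slopes $\nu$. The classes with Hodge slopes at most $\mu$ form a closed subvariety $\bM_\nu^{\leq\mu}$, and those with Hodge slopes $\mu$ form an open subvariety $\bM_\nu^\mu$ of it.
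\item Suppose that $\nu$ is isoclinic. Then $H^{2i+1}(\bM_\nu^{\leq\mu},\cS_\mu)=0$, the geometric Frobenius acts on $H^{2i}(\bM_\nu^{\leq\mu},\cS_\mu)$ as the scalar $p^i$, and
\[
\dim H^{2i}(\bM_\nu^{\leq\mu},\cS_\mu)=\sum_{\lambda\in\Lambda_\nu,\ n(\lambda)-n(\mu)=i}K_{\mu\lambda}.
\]
\item For arbitrary $\nu$ and every power $q$ of $p$,
\[
\#\bM_\nu^\mu(\F_q)=\sum_{\lambda\in\Lambda_\nu}q^{n(\lambda)-n(\mu)}\,[x^\lambda]P_\mu(x;q^{-1}).
\]
\end{enumerate}
\end{theorem}

Here $\cS_\mu$ is the Satake sheaf. It comes from the intersection complex of the Schubert variety that contains the relative position of $M$ and $\varphi M$, and it equals $\Q_l$ on $\bM_\nu^\mu$; see Subsection \ref{sub:descent}. It is the constant sheaf for $\mu=(1,\dots,1,0,\dots,0)$, which is the case of $p$-divisible groups. It is also constant for $\mu=(e,0,\dots,0)$, where $\bM_\nu^{\leq\mu}=\bM_\nu$. Thus for isoclinic $\nu$,
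\[
\sum_i\dim H^{2i}(\bM_\nu,\Q_l)\,y^i=\sum_{\lambda\in\Lambda_\nu}y^{n(\lambda)}.
\]
For supersingular $p$-divisible groups of dimension $g$, the sum of the Betti numbers is the $g$-th Catalan number; see Section \ref{sec:app}.

The function $n$ attains its maximum on $\Lambda_\nu$ at a single element, whose partial sums are $\lceil\nu_1+\dots+\nu_j\rceil$. This is the weight that occurs in the dimension formula and in the Chen--Zhu formula. The other elements of $\Lambda_\nu$ give the cohomology in all lower degrees.

\subsection{On the proof of the Main Theorem}
Part (a) follows from general results on quotients in characteristic $p$. Part (c) is reduced to the isoclinic case by the slope filtration. The main work is in part (b). We add to an isoclinic $F$-crystal a flag between $M$ and $\varphi M$, and decompose the resulting moduli space into cells in two steps.
\vskip 0.1in
\noindent{\bf Step (1)}: Attach to each flagged $F$-crystal a canonical norm, its \emph{level norm}.

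This norm imitates the level module of \cite{VasiuRec,Xiao}, which is built from intersections $\bigcap_i\varphi^{-i}(H)$. We first twist by an irrational slope slightly smaller than the Newton slope. The positions of the flag relative to the norm then form a word. The words that occur are exactly the rational parking functions, and each word determines the position of the norm (Proposition \ref{prop:fixed}).
\vskip 0.1in
\noindent{\bf Step (2)}: Show that the classes with a given word form a variety with the compactly supported cohomology of an affine space (Theorem \ref{thm:cells}).

The level norm is an infimum, so it is semicontinuous, and this orders the cells. It is also almost invariant under $\varphi$. This replaces $J$ by a parahoric subgroup, to which Lang's theorem applies.
\vskip 0.1in
\noindent{\it Notes.} McCammond, Thomas and Williams \cite{MTW} characterized parking functions as the words whose action on a Weyl chamber has a fixed point. Proposition \ref{prop:fixed} is a variant of their theorem and uses their convexity argument. Our action has a drift and a barrier, which make the fixed point unique even when $\gcd(r,e)>1$. Cells indexed by parking functions and Dyck paths are familiar from affine Springer fibers \cite{GMV,GMO}. Dyck paths also occur in the traces that Kret \cite{Kret} computed to count points on basic strata of Shimura varieties; those traces are closely related to the minuscule isoclinic case of (c).

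We do not determine the ring structure in (b), nor the cohomology for non-isoclinic $\nu$. The latter can be nonzero in odd degrees; see Example \ref{ex:rank2}.

\section{Moduli spaces}

\subsection{Families of lattices}
Let $(N,\varphi)$ be the $F$-isocrystal with slopes $\nu$. We take $N=B(k)^r$ and $\varphi=b\sigma$ with $b\in\GL_r(\Q_p)$. Put $J=\mathrm{Aut}(N,\varphi)$. This group contains $b$, is normalized by $\sigma$, and does not change if $k$ is enlarged. It is a product of groups $\GL_m(D)$, with $D$ a central division algebra of degree $h$ over $\Q_p$ and $\sum mh=r$. Hence the prime-to-$p$ part of the order of any compact subgroup of $J$ divides $\kappa$.

Let $\Gr$ be the Witt vector affine Grassmannian of lattices in $N$. A \emph{family of lattices} is a morphism to $\Gr$. We use the following facts from \cite{BS}; see also \cite{Zhu}.
\begin{itemize}
\item The sublattices $M$ of a given colength in a lattice $L$ form a projective variety. There is a determinant line bundle $\det(L/M)$, multiplicative in short exact sequences, and it is ample.
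\item Line bundles on perfect schemes satisfy descent along finite surjections.
\item A proper morphism of varieties that is bijective on $k$-points is an isomorphism.
\end{itemize}

\begin{lemma}\label{lem:intersect}
Let $(L_i)_{i\geq0}$ be families of lattices on a variety $S$, and put $L(s)=\bigcap_iL_i(s)$. The set of $s$ for which $L(s)$ has colength at most $c$ in $L_0(s)$ is closed. If the colength is finite and constant, then $L$ is a family of lattices. The dual statements hold for sums.
\end{lemma}
\begin{proof}
The sublattices of colength $c$ in $L_0(s)$ that lie in every $L_i(s)$ form a variety proper over $S$. Its image is the set in question. If the colength of $L(s)$ is always $c$, this variety maps bijectively, hence isomorphically, to $S$.
\end{proof}

Let $X\subset\Gr$ be the closed locus where $\varphi M\subset M$. Its $J$-orbits are the isomorphism classes of $F$-crystals with Newton slopes $\nu$. By the finiteness theorem of Rapoport and Zink \cite{RZ} (see also \cite{HV}), some bounded subset of $X$ meets every $J$-orbit.

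Let $\bd=(d_1,\dots,d_m)$ be integers with $0\leq d_t\leq r$ and sum $e$. Put $D_t=d_1+\dots+d_t$. A \emph{chain of type $\bd$} is a sequence of lattices
\[
M_0\supset M_1\supset\dots\supset M_e=\varphi M_0
\]
with quotients of length one, such that $pM_{D_{t-1}}\subset M_{D_t}$ for all $t$. When $e>0$, we extend it to all indices by $M_{i+e}=\varphi M_i$. Let $Y_\bd$ be the space of chains of type $\bd$. The map $Y_\bd\to X$ given by $M_0$ is projective, $J$-equivariant and defined over $\F_p$.

\subsection{Quotients}
\begin{proposition}\label{prop:quotient}
Let $V$ be $X$ or $Y_\bd$. Let $Z\subset V$ be a closed bounded subvariety over $\F_p$ that meets every $J$-orbit. There is a projective variety $J\backslash V$ over $\F_p$, independent of $Z$, with a finite surjection $Z\to J\backslash V$ whose geometric fibers are the intersections of $Z$ with the $J$-orbits.
\end{proposition}
\begin{proof}
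The set of $g\in J$ with $gZ\cap Z\neq\emptyset$ is bounded, hence relatively compact. An open subgroup of $J$ fixes $Z$ pointwise. Therefore the orbit relation $R\subset Z\times Z$ is a finite union of graphs of isomorphisms between closed subvarieties. It is a finite equivalence relation, and it is defined over $\F_p$ because $\sigma$ normalizes $J$. The same argument shows that every bounded part of $V$ is covered by finitely many translates of $Z$. So $Z$ also meets every orbit over $k'$.

By \cite[Theorem 6]{Kollar}, a finite set-theoretic equivalence relation on a scheme of finite type over $\F_p$ has a geometric quotient: there is a finite morphism to an algebraic space, which is a categorical quotient and whose geometric fibers are the equivalence classes. Apply this to a projective model of $Z$, and let $J\backslash V$ be the perfection of the quotient. It is proper. Enlarging $Z$ gives a proper bijection of quotients, hence an isomorphism.

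It remains to find an ample line bundle. First let $V=X$, and consider the $J$-equivariant line bundle $\omega=\det(M/\varphi M)$. Choose a $\varphi$-stable lattice $L$ that contains all members of $Z$, and put $\mathcal L=\det(L/M)$. As $\varphi L/\varphi M$ is the Frobenius pullback of $L/M$, we have $\det(L/\varphi M)\cong\mathcal L^p$. So $\omega|_Z\cong\mathcal L^{p-1}$ is ample. For $V=Y_\bd$, take $\omega=\bigotimes_{i=0}^e\det(M_i/\varphi M_i)$, which is ample on $Z$ for the same reason.

The stabilizer of a geometric point is compact. It acts on the fiber of $\omega$ through a continuous character, whose order divides $\kappa$. Hence the isomorphisms between the two pullbacks of $\omega^\kappa$ to the graphs that cover $R$ agree on overlaps. They glue to a descent datum, so $\omega^\kappa$ descends to $J\backslash V$. The descended bundle is ample, because its pullback along a finite surjection is ample.
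\end{proof}

Put $\bM_\nu=J\backslash X$ and $\bY_\bd=J\backslash Y_\bd$. The condition that the Hodge slopes are at most $\mu$ is closed, $J$-invariant and defined over $\F_p$. This proves Theorem \ref{thm:main}(a).

If $q=p^s$, the $\F_q$-points of these quotients are the $J$-orbits stable under $\sigma^s$, or equivalently under $\varphi^s$. So $\bM_\nu(\F_q)$ is the set of classes of those $\mathcal M$ over $k$ for which $(\sigma^s)^*\mathcal M\cong\mathcal M$.

\subsection{Satake sheaves}\label{sub:descent}
Let $\cH$ be the quotient stack of the variety of sublattices of colength $e$ in $W^r$ by the perfect algebraic group $\GL_r(W/p^{e+1})$. Its stabilizers are connected, being unit groups of rings. Let $\pi:\cH_\bd\to\cH$ classify flags of type $\bd$ between the two lattices. Sending $M$ to the pair $(M,\varphi M)$ gives a $J$-invariant morphism $h:X\to\cH$, and $Y_\bd=X\times_\cH\cH_\bd$. Let $\bar\pi:\bY_\bd\to\bM_\nu$ be the induced map. Fix $Z\subset X$ as in Proposition \ref{prop:quotient}.

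\begin{lemma}\label{lem:descent}
There is an exact functor $\cK\mapsto\cK^\natural$, compatible with Frobenius, from bounded constructible $\Q_l$-complexes on $\cH$ to those on $\bM_\nu$. The pullback of $\cK^\natural$ to $Z$ is $h^*\cK$. Moreover, $\Q_l^\natural=\Q_l$ and $(R\pi_*\Q_l)^\natural=R\bar\pi_*\Q_l$.
\end{lemma}
\begin{proof}
Regard $J$ as a locally profinite scheme. Let $Z_\bullet$ be the nerve of the action groupoid restricted to $Z$, so that
\[
Z_i=\{(x,g_1,\dots,g_i)\in Z\times J^i\mid g_1x,\dots,g_ix\in Z\}.
\]
It has augmentations $h:Z_\bullet\to\cH$ and $\epsilon:Z_\bullet\to\bM_\nu$. For coefficients $\Z/l^a$, put $\cK^\natural=R\epsilon_*h^*\cK$.

Each $Z_i$ is an inverse limit of finite $\bM_\nu$-schemes, so $R\epsilon_*$ commutes with base change. The fiber of $Z_\bullet$ over the class of $x$ is the nerve of a groupoid equivalent to the stabilizer $J_x$. Thus the stalk of $\cK^\natural$ is the continuous cohomology of $J_x$ with coefficients in $\cK_{h(x)}$. The order of $J_x$ is prime to $l$. Also $J_x$ acts trivially on the cohomology of $\cK_{h(x)}$, since the stabilizer of $h(x)$ is connected. So $\epsilon^*\cK^\natural\to h^*\cK$ is an isomorphism. In particular $\cK^\natural$ is bounded and constructible, and $R\epsilon_*$ preserves the constant sheaf.

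The same argument applies to $Z_\bullet\times_\cH\cH_\bd\to\bY_\bd$, so proper base change gives the formula for $R\pi_*$. Finally, pass to the limit over $a$ and invert $l$.
\end{proof}

Let $\IC_\mu$ be the intersection complex of the closure of the stratum $\mu$ of $\cH$, normalized to be $\Q_l$ in degree $0$ on that stratum. Define $\cS_\mu=\IC_\mu^\natural$. It is supported on $\bM_\nu^{\leq\mu}$.

We recall two consequences of the geometric Satake equivalence \cite{Lusztig,Zhu}. First, the stalk of $\IC_\mu$ on the stratum $\lambda$ has total dimension $K_{\mu\lambda}$. So $\IC_\mu$ and $\cS_\mu$ are constant on their supports when $V_\mu$ is an exterior or symmetric power. Second, convolution of the complexes $\IC_\mu$ corresponds to tensor product. To state what we need, write
\[
{\textstyle\bigwedge^{\bd}}=\bigotimes_t{\textstyle\bigwedge^{d_t}}\mathbb C^r=\bigoplus_\mu V_\mu^{\oplus a_{\bd\mu}},\qquad
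b(\bd)=\sum_t\binom{d_t}{2}.
\]
The map $\pi$ is a bundle with fiber the product $\mathrm{Fl}_\bd$ of the complete flag varieties of the spaces $k^{d_t}$, followed by the convolution map for $\bigwedge^\bd$. Hence over $k$,
\begin{equation}\label{eq:satake}
R\pi_*\Q_l\cong H^*(\mathrm{Fl}_\bd)\otimes\bigoplus_\mu\IC_\mu[-2(n(\mu)-b(\bd))]^{\oplus a_{\bd\mu}}.
\end{equation}
If $\bd$ is the partition conjugate to $\mu$, then the convolution map is a semismall resolution, and $\IC_\mu$ is a direct summand of $R\pi_*\Q_l$ over $\F_p$. We write $[\bd]_y=\sum_i\dim H^{2i}(\mathrm{Fl}_\bd)\,y^i$.

\section{Level norms}\label{sec:norms}
In this section and the next one, $\nu$ is isoclinic and $e>0$. (If $e=0$, all the moduli spaces are points and all our statements about them are trivial.) Fix an \emph{irrational} number $\theta$ such that
\[
0<\delta:=e(1-r\theta)<\frac1{2r^2}.
\]
Thus $\theta$ is positive and slightly smaller than $1/r$.

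\subsection{Norms}
Let $v$ be the valuation of $B(k)$. A \emph{norm} on $N$ is a function $\alpha:N\to\R\cup\{\infty\}$, finite away from $0$, such that $\alpha(cx)=v(c)+\alpha(x)$ and $\alpha(x+x')\geq\min(\alpha(x),\alpha(x'))$. Its balls $\{\alpha\geq c\}$ are lattices. A lattice $M$ gives the norm $v_M(x)=\max\{i\in\Z\mid x\in p^iM\}$.

A basis $(x_j)$ \emph{splits} $\alpha$ if $\alpha(\sum c_jx_j)=\min_j\alpha(c_jx_j)$. Any two norms have a common splitting basis, and
\[
\vol(\alpha)=\sum_j\alpha(x_j)-v(\det(x_1,\dots,x_r))
\]
does not depend on the splitting basis; see \cite[\S1]{BT}.

Hence, if $\alpha\leq v_M$, there is a basis $(x_j)$ of $M$ that splits $\alpha$ and such that the numbers $z_j=-\alpha(x_j)$ form a point of the cone
\[
\mathcal C=\{z\in\R^r\mid z_1\geq\dots\geq z_r\geq0\}.
\]
We call such a basis \emph{adapted}, and we call $z$ the \emph{position} of $(M,\alpha)$. The position is a complete invariant of the pair under $\GL(N)$.

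\begin{definition}
The \emph{level norms} of a chain $(M_i)$ are
\[
\alpha_i=\inf_{h\geq0}\,(v_{M_{i-h}}-h\theta)\qquad(i\in\Z).
\]
\end{definition}

As $N$ is isoclinic, $v_{M_{i-h}}-v_{M_i}-h/r$ is bounded on $N\setminus\{0\}$, uniformly in $h$. Since $\theta<1/r$, only finitely many $h$ matter, and $\alpha_i$ is a norm. Clearly
\begin{equation}\label{eq:recursion}
\alpha_i=\min(v_{M_i},\alpha_{i-1}-\theta),\qquad\alpha_{i+e}=\alpha_i\circ\varphi^{-1}.
\end{equation}
These relations characterize the level norms. Indeed, for any solution and any $H\geq1$,
\[
\alpha_i=\min\Bigl(\min_{0\leq h<H}(v_{M_{i-h}}-h\theta),\ \alpha_{i-H}-H\theta\Bigr),
\]
and the last term tends to infinity with $H$, by the second relation.

\subsection{Words}
A \emph{block} of size $d$ is a sequence $u=(u_1,\dots,u_d)$ of distinct elements of $\{1,\dots,r\}$. Put
\[
|u|=\sum_{a=1}^d\#\{j\mid 1\leq j<u_a,\ j\notin\{u_1,\dots,u_{a-1}\}\}.
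\]
Define $\Phi_u:\mathcal C\to\mathcal C$ as follows. For $a=1,\dots,d$, perform one \emph{step}: add $\theta$ to all coordinates, subtract $1$ from the coordinate $u_a$, and \emph{reset} that coordinate to $0$ if it has become negative. After the last step, sort the coordinates. Before sorting, the result is
\begin{equation}\label{eq:Phi}
z'_{u_a}=\max\bigl(z_{u_a}+d\theta-1,\ (d-a)\theta\bigr),\qquad z'_j=z_j+d\theta\quad(j\notin u).
\end{equation}

\begin{lemma}\label{lem:block}
Let $(M,\alpha)$ have position $z\in\mathcal C$. Let $M=M^0\supset\dots\supset M^d\supset pM$ be a flag with $M^{a-1}/M^a$ of length one. Put $\alpha^0=\alpha$ and $\alpha^a=\min(v_{M^a},\alpha^{a-1}-\theta)$.
\begin{enumerate}[(a)]
\item There are an adapted basis $(x_j)$ and a block $u$ such that each $M^a$ is spanned by $px_{u_1},\dots,px_{u_a}$ and the remaining $x_j$. The position of $(M^d,\alpha^d)$ is $\Phi_u(z)$.
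\item If the $z_j$ are distinct, then $u$ is unique. The flags with a given $u$ form a Schubert cell of dimension $|u|$, relative to the complete flag in $M/pM$ formed by the images of the lattices $M\cap\{\alpha\geq-z_j\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
An adapted basis stays adapted if each $x_j$ is replaced by a unit multiple of itself plus a $W(k)$-linear combination of the $x_{j'}$ with $j'>j$. Modulo $p$, these changes fill the Borel subgroup that fixes the subspaces $\langle x_j,\dots,x_r\rangle$. The Bruhat decomposition therefore gives the basis and the block in (a). The Borel orbit of the coordinate flag attached to $u$ has dimension $|u|$. If the $z_j$ are distinct, then $\langle x_j,\dots,x_r\rangle$ is the image of $M\cap\{\alpha\geq-z_j\}$, which proves (b).

The minimum of two norms split by the same basis is split by that basis. In passing from $M^{a-1}$ to $M^a$ we replace $x_{u_a}$ by $px_{u_a}$. The recursion for $\alpha^a$ thus changes the numbers $z_j$ by exactly one step. This proves the last assertion of (a).
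\end{proof}

A \emph{word of type $\bd$} is a sequence $w=(u^1,\dots,u^m)$ of blocks of sizes $d_1,\dots,d_m$. Put $|w|=\sum_t|u^t|$ and $\Phi_w=\Phi_{u^m}\circ\dots\circ\Phi_{u^1}$. The \emph{content} of $w$ is the vector $\lambda$, where $\lambda_j$ is the number of occurrences of $j$. We call $w$ a \emph{parking word} if $\lambda\in\Lambda_\nu$.

\subsection{Fixed points}
\begin{proposition}\label{prop:fixed}
The map $\Phi_w$ has a fixed point if and only if $w$ is a parking word. In that case the fixed point $z$ is unique, and each vector $z^{(t)}=\Phi_{u^t}\cdots\Phi_{u^1}(z)$ has distinct coordinates.
\end{proposition}
\begin{proof}
Write $S_j$ for the sum of the first $j$ coordinates, and let $\lambda$ be the content of $w$. We have $0<je/r-je\theta<1/r$ and $S_j(\lambda)-je/r\in\frac1r\Z$. Hence the three conditions
\[
S_j(\lambda)\geq je/r,\qquad S_j(\lambda)>je\theta,\qquad S_j(\lambda)\geq je\theta
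\]
are equivalent. Resetting and sorting can only increase $S_j$. So for all $z\in\mathcal C$,
\begin{equation}\label{eq:drift}
S_j(\Phi_w(z))\geq S_j(z)+je\theta-S_j(\lambda).
\end{equation}
Thus a word with a fixed point is a parking word.

Conversely, let $w$ be a parking word. By \eqref{eq:Phi}, the map $\Phi_w$ is continuous and preserves the coordinatewise order. So the sequence $\Phi_w^i(0)$ is increasing, and it suffices to show that the set of $z$ with $z\leq\Phi_w(z)$ is bounded. Take such a $z$, put $z_{r+1}=0$, and suppose that $z_j-z_{j+1}>2m+1$ for some $j$. A block moves each coordinate by at most $1$. Hence, during the whole word, the first $j$ coordinates remain the $j$ largest ones and are never reset. Then \eqref{eq:drift} is an equality, so $S_j(\Phi_w(z))<S_j(z)$, a contradiction. Therefore $\Phi_w^i(0)$ converges to a fixed point.

Now let $z$ be any fixed point. Repeat the $e$ steps of $w$, and the sorting permutations, periodically in both directions of time. Follow each coordinate through the sortings. This gives $r$ periodic trajectories. If one of them were never reset, a positive multiple of $\theta$ would be an integer. So every trajectory is reset periodically. Its value at time $i$ is congruent to $(i-i')\theta$ modulo $\Z$, where $i'\leq i$ is the time of its last reset. At most one trajectory is reset at each step, and $\theta$ is irrational. So at every time the $r$ values are distinct.

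The same argument shows that all fixed points lie in the countable set $(\Z+\theta\Z)^r$. The map \eqref{eq:Phi} and the sorting map are $1$-Lipschitz for the Euclidean metric. The fixed locus of a $1$-Lipschitz self-map of a convex subset of Euclidean space is convex. A nonempty countable convex set is a point.
\end{proof}

Let $(M_i)$ be a chain of type $\bd$. Apply Lemma \ref{lem:block}(a) to the pair $(M_{D_{t-1}},\alpha_{D_{t-1}})$ and the flag $M_{D_{t-1}}\supset\dots\supset M_{D_t}$, for $t=1,\dots,m$. This gives a word $w$. By \eqref{eq:recursion}, the position of $(M_0,\alpha_0)$ is fixed by $\Phi_w$. So $w$ is a parking word, and all the positions $z^{(t)}$ have distinct coordinates. By Lemma \ref{lem:block}(b), the word $w$ is uniquely determined. We call it the \emph{word of the chain}. It is invariant under $J$ and under $\sigma$.

\section{Cells}
Let $Y_w\subset Y_\bd$ be the set of chains with word $w$, and let $\bC_w$ be its image in $\bY_\bd$.

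\begin{theorem}\label{thm:cells}
The variety $\bY_\bd$ is the disjoint union of the $\bC_w$, where $w$ runs over the parking words of type $\bd$.
\begin{enumerate}[(a)]
\item The words can be ordered so that the union of the $\bC_w$ over each initial segment is a closed subvariety defined over $\F_p$.
\item Each $\bC_w$ is geometrically irreducible of dimension $|w|$. Its compactly supported cohomology is $\Q_l(-|w|)$ in degree $2|w|$ and zero in all other degrees.
\end{enumerate}
\end{theorem}

\subsection{Proof of part (a)}
For $0\leq t<m$, $0\leq a\leq d_{t+1}$ and $c\in\R$, consider the function
\[
f_{t,a,c}=\mathrm{length}\bigl(M_{D_t}/(M_{D_t+a}\cap\{\alpha_{D_t}\geq c\})\bigr)
\]
on $Y_\bd$. We have
\begin{equation}\label{eq:ball}
\{\alpha_i\geq c\}=\bigcap_{h\geq0}p^{\lceil c+h\theta\rceil}M_{i-h}.
\end{equation}
So by Lemma \ref{lem:intersect}, an upper bound on $f_{t,a,c}$ is a closed condition.

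Put $z=z^{(t)}$ and $u=u^{t+1}$. In the basis of Lemma \ref{lem:block}(a) we find
\[
f_{t,0,c}=\sum_j\max(0,\lceil c+z_j\rceil),\qquad
f_{t,a,c}-f_{t,a-1,c}=\begin{cases}1&\text{if }c+z_{u_a}\leq0,\\0&\text{otherwise.}\end{cases}
\]
As $w$ determines $z^{(t)}$, each function $f_{t,a,c}$ is constant on $Y_w$. Conversely, these functions determine the numbers $z_j$ and $z_{u_a}$. They therefore determine $w$, because the $z_j$ are distinct.

Write $w'\preceq w$ if each of these functions is at most as large on $Y_{w'}$ as on $Y_w$. This is a partial order, and $\bigcup_{w'\preceq w}Y_{w'}$ is closed. This union is stable under $J$ and $\sigma$, so its image in $\bY_\bd$ is closed and defined over $\F_p$. Any total order that refines $\preceq$ has the required property. \qed

\subsection{Galleries}
Fix a parking word $w$ with fixed point $z$. A \emph{gallery} consists of a pair $(M_0,\alpha_0)$ in position $z$ and lattices $M_0\supset\dots\supset M_e$, subject to the following condition. Define $\alpha_i=\min(v_{M_i},\alpha_{i-1}-\theta)$ for $1\leq i\leq e$. Then for every $t$, the flag $M_{D_{t-1}}\supset\dots\supset M_{D_t}$ lies in the Schubert cell $u^t$ of Lemma \ref{lem:block}(b). The final pair $(M_e,\alpha_e)$ is again in position $z$. This definition does not involve $\varphi$.

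The finite values of a norm in position $z$ lie in $\bigcup_j(-z_j+\Z)$, so they occupy at most $r$ classes modulo $\frac1r\Z$. Choose $c\in\R$ such that $c+\frac1r\Z$ has distance at least $1/(2r^2)>\delta$ from these values. For such a norm, put
\[
L_i(\alpha)=\{\alpha\geq c+i/r\}\qquad(i\in\Z).
\]
Then $L_{i+r}(\alpha)=pL_i(\alpha)$.

\begin{lemma}\label{lem:almost}
For every gallery and every $i$, we have $L_i(\alpha_e)=L_{i+e}(\alpha_0)$.
\end{lemma}
\begin{proof}
The recursion gives $\alpha_e\leq\alpha_0-e\theta$. The initial and final pairs have the same position, so $\vol(\alpha_e)=\vol(\alpha_0)-e$. Hence
\[
\vol(\alpha_0-e\theta)-\vol(\alpha_e)=e-re\theta=\delta.
\]
On a common splitting basis, the values of $\alpha_0-e\theta-\alpha_e$ are therefore non-negative with sum $\delta$. It follows that $\alpha_0-e\theta-\delta\leq\alpha_e\leq\alpha_0-e\theta$. As $e\theta=e/r-\delta/r$, the norms $\alpha_e$ and $\alpha_0-e/r$ differ by at most $\delta$. The lemma follows from the choice of $c$.
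\end{proof}

\begin{corollary}\label{cor:nonempty}
The set $Y_w$ is nonempty.
\end{corollary}
\begin{proof}
Take any gallery. Let $\varphi'$ be the $\sigma$-linear bijection of $N$ that sends an adapted basis of $(M_0,\alpha_0)$ to one of $(M_e,\alpha_e)$. Lemma \ref{lem:almost} gives $\varphi'L_i(\alpha_0)=L_{i+e}(\alpha_0)$, so $\varphi'^rL_0(\alpha_0)=p^eL_0(\alpha_0)$. Thus $(N,\varphi')$ is isoclinic of slope $e/r$, and it is isomorphic to $(N,\varphi)$. Extend the gallery periodically by $\varphi'$. Its norms satisfy \eqref{eq:recursion}, so they are the level norms of the resulting chain. This chain has word $w$.
\end{proof}

\subsection{Proof of part (b)}
We first reduce to a compact group. For a chain in $Y_w$, Lemma \ref{lem:almost} says that $\varphi L_i(\alpha_0)=L_{i+e}(\alpha_0)$. Fix one sequence $L=(L_i)$ that arises in this way. Let $P\subset\GL(N)$ be its stabilizer, and put $F(g)=\varphi g\varphi^{-1}$.

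The group $P$ is the unit group of an $F$-stable order in $\mathrm{End}(N)$. So it is a connected pro-algebraic group, defined over $\F_p$ with Frobenius $F$. If another chain in $Y_w$ gives the sequence $L'$, then $L'=gL$ for some $g\in\GL(N)$, because both initial pairs have position $z$. Then $g^{-1}F(g)\in P$. By Lang's theorem, we may choose $g$ in $J$.

By \eqref{eq:ball} and Lemma \ref{lem:intersect}, the balls of $\alpha_0$ are families of lattices on $Y_w$. So the chains in $Y_w$ that give the sequence $L$ form a bounded closed subvariety $Y'$ of $Y_w$. The morphism $Y'\to\bC_w$ is finite and surjective. Its fibers are the orbits of $J\cap P=P^F$, which acts on $Y'$ through a finite quotient. Therefore
\begin{equation}\label{eq:invariants}
H_c^*(\bC_w)=H_c^*(Y')^{P^F}.
\end{equation}

Next we describe $Y'$. Let $\Omega$ be the set of pairs $(M,\alpha)$ in position $z$ with $L_i(\alpha)=L_i$ for all $i$. It is a single $P$-orbit. Fix $o\in\Omega$ and let $Q\subset P$ be its stabilizer. The group $Q$ is connected, being the unit group of an order. Let $G$ be the variety of galleries whose initial pair lies in $\Omega$. Define $\beta,\tau:G\to\Omega$ by
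\[
\beta(\gamma)=(M_0,\alpha_0),\qquad\tau(\gamma)=(\varphi^{-1}M_e,\ \alpha_e\circ\varphi).
\]
The map $\tau$ takes values in $\Omega$ by Lemma \ref{lem:almost}. For $g\in P$ we have $\beta(g\gamma)=g\beta(\gamma)$ and $\tau(g\gamma)=F^{-1}(g)\tau(\gamma)$.

By Lemma \ref{lem:intersect}, the balls of the successive norms in a gallery, and the flags of Lemma \ref{lem:block}(b), vary in families. So $\tau$ is a morphism, and $G_o=\beta^{-1}(o)$ is a tower of Zariski locally trivial bundles of Schubert cells. Hence $H_c^*(G_o)$ is one-dimensional and lies in degree $2|w|$. Since \eqref{eq:recursion} characterizes the level norms,
\[
Y'=\{\gamma\in G\mid\beta(\gamma)=\tau(\gamma)\}.
\]

For large $a$, the subgroup $\{g\in P\mid(g-1)L_i\subset L_{i+a}\text{ for all }i\}$ acts trivially on $G$. It is connected, normal and $F$-stable. Let $\bar P$ and $\bar Q$ be the quotients of $P$ and $Q$ by it. Then $P^F$ surjects onto the finite group $\Gamma=\bar P^F$. Put
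\begin{align*}
\widetilde Y&=\{(g,\gamma)\in\bar P\times G_o\mid F^{-1}(g)^{-1}g\cdot o=\tau(\gamma)\},\\
U&=\{(g',\gamma)\in\bar P\times G_o\mid g'\cdot o=\tau(\gamma)\}.
\end{align*}
We obtain three torsors
\[
Y'\longleftarrow\widetilde Y\longrightarrow U\longrightarrow G_o.
\]
The left map, $(g,\gamma)\mapsto g\gamma$, is a $\Gamma$-equivariant $\bar Q$-torsor. The middle map is a base change of the Lang map $g\mapsto F^{-1}(g)^{-1}g$, so it is a $\Gamma$-torsor. The right map is a $\bar Q$-torsor.

For a torsor under a connected group, the higher direct images with compact support of $\Q_l$ are constant. So the last two maps give
\[
H_c^i(\widetilde Y)^\Gamma=H_c^i(U)\cong H_c^{i-2|w|}(\bar Q).
\]
Take $\Gamma$-invariants in the Leray spectral sequence of the first map. By \eqref{eq:invariants} we get
\[
E_2^{ij}=H_c^i(\bC_w)\otimes H_c^j(\bar Q)\ \Longrightarrow\ H_c^{i+j-2|w|}(\bar Q).
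\]
Let $i_-$ and $i_+$ be the least and greatest degrees of $H_c^*(\bC_w)$, and define $j_-$ and $j_+$ likewise for $\bar Q$. No nonzero differential enters or leaves the corners $(i_-,j_-)$ and $(i_+,j_+)$. Comparing extreme degrees gives $i_\pm+j_\pm=2|w|+j_\pm$, so $i_-=i_+=2|w|$. The spectral sequence then degenerates, and $H_c^{2|w|}(\bC_w)$ is one-dimensional.

Finally, $U$ is irreducible and surjects onto $\bC_w$. So $\bC_w$ is geometrically irreducible. Its top cohomology lies in degree $2\dim\bC_w$, so its dimension is $|w|$ and this cohomology is $\Q_l(-|w|)$. \qed

\section{Proof of the Main Theorem}

\subsection{Notations}
For a subset $I\subset\{1,\dots,r\}$ of size $d$, put
\[
\ell(I)=\#\{(i,j)\mid i<j,\ i\notin I,\ j\in I\}=\sum_{j\in I}(j-1)-\binom d2.
\]
If the block $u$ is an ordering of $I$, then $|u|$ is $\ell(I)$ plus the number of inversions of $u$. For arbitrary $\nu$, define
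\begin{equation}\label{eq:A}
A_{\nu,\bd}(y)=\sum_{(I_1,\dots,I_m)}y^{\sum_t\ell(I_t)}
=\sum_{\lambda\in\Lambda_\nu}\dim\bigl({\textstyle\bigwedge^\bd}\bigr)_\lambda\;y^{n(\lambda)-b(\bd)}.
\end{equation}
The first sum is over the sequences of subsets of sizes $d_1,\dots,d_m$ whose total content lies in $\Lambda_\nu$. For isoclinic $\nu$, summing over the parking words of type $\bd$ gives
\begin{equation}\label{eq:words}
\sum_wy^{|w|}=[\bd]_y\,A_{\nu,\bd}(y).
\end{equation}

\subsection{The cohomology}
Let $\nu$ be isoclinic. By Theorem \ref{thm:cells} and the long exact sequences for closed subvarieties, $\bY_\bd$ has no cohomology of odd degree. The classes of the closures of the cells form a basis of the dual of $H^*(\bY_\bd)$. These closures are defined over $\F_p$, so Frobenius acts on $H^{2i}(\bY_\bd)$ as the scalar $p^i$.

Take $\bd$ conjugate to $\mu$. By Subsection \ref{sub:descent}, $H^*(\bM_\nu^{\leq\mu},\cS_\mu)$ is a Frobenius-equivariant direct summand of $H^*(\bY_\bd)$. This gives the first two assertions of Theorem \ref{thm:main}(b).

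Put $B_\mu(y)=\sum_i\dim H^{2i}(\bM_\nu^{\leq\mu},\cS_\mu)\,y^i$. For arbitrary $\bd$, compute the Poincar\'e polynomial of $\bY_\bd$ in two ways: by \eqref{eq:satake} and Lemma \ref{lem:descent}, and by \eqref{eq:words} and \eqref{eq:A}. After cancelling $[\bd]_y\,y^{-b(\bd)}$, we get
\[
\sum_\mu a_{\bd\mu}\,y^{n(\mu)}B_\mu(y)=\sum_\mu a_{\bd\mu}\sum_{\lambda\in\Lambda_\nu}K_{\mu\lambda}\,y^{n(\lambda)}.
\]
When $\bd$ runs over the conjugates of the partitions $\mu$, the matrix $(a_{\bd\mu})$ is unitriangular. So the two sums agree term by term. This proves Theorem \ref{thm:main}(b).

\subsection{The number of isomorphism classes}
Now let $\nu$ be arbitrary and let $q=p^s$. Call a $J$-orbit \emph{rational} if it is stable under $\varphi^s$.

\begin{lemma}\label{lem:burnside}
Let $f:V\to V'$ be a map of sets that commutes with the actions of $J$ and $\varphi$. Let $x\in V'$ have a rational orbit, and suppose that $J_x$ acts on $f^{-1}(x)$ through a finite group. Suppose that every $\psi\in J\varphi^s$ that fixes $x$ has exactly $c$ fixed points on $f^{-1}(x)$. Then exactly $c$ rational orbits lie above $Jx$.
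\end{lemma}
\begin{proof}
Let $\Gamma$ be the finite group and fix one such $\psi$. We must count the $\psi$-stable $\Gamma$-orbits in $f^{-1}(x)$. Each of them contributes $\#\Gamma$ to $\sum_{g\in\Gamma}\#\mathrm{Fix}(g\psi)=c\cdot\#\Gamma$, and the other orbits contribute nothing.
\end{proof}

A \emph{coarse chain of type $\bd$} is a sequence of lattices $(M_t)_{t\in\Z}$ such that $M_{t+m}=\varphi M_t$, and such that $pM_{t-1}\subset M_t\subset M_{t-1}$ with $\dim M_{t-1}/M_t=d_t$ for $1\leq t\leq m$.

\begin{proposition}\label{prop:count}
There are $A_{\nu,\bd}(q)$ rational orbits of coarse chains of type $\bd$.
\end{proposition}
\begin{proof}
First let $\nu$ be isoclinic. By Theorem \ref{thm:cells}, the trace formula and \eqref{eq:words}, we have $\#\bY_\bd(\F_q)=[\bd]_qA_{\nu,\bd}(q)$. Apply Lemma \ref{lem:burnside} to the map from chains to coarse chains. Each $\psi$ defines $\F_q$-structures on the spaces $M_{t-1}/M_t$, so $c=[\bd]_q$. This proves the isoclinic case.

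In general we use induction on the number of distinct slopes. Write $N=N'\oplus N''$, where every slope of $N'$ is greater than every slope of $N''$. Let $r'$ be the rank of $N'$. Then $J=J'\times J''$ and $\Lambda_\nu=\Lambda_{\nu'}\times\Lambda_{\nu''}$. Splitting each $I_t$ into its parts below and above $r'+\frac12$ gives
\[
A_{\nu,\bd}(q)=\sum_{\bd'+\bd''=\bd}q^{\sum_td''_t(r'-d'_t)}A_{\nu',\bd'}(q)A_{\nu'',\bd''}(q).
\]
A coarse chain in $N$ gives coarse chains $M'_t=M_t\cap N'$ and $M''_t=\mathrm{pr}_{N''}(M_t)$, of types $\bd'$ and $\bd''$ with sum $\bd$. Fix $(M'_t)$ and $(M''_t)$, and let $E$ be the set of coarse chains above them. We will check the hypotheses of Lemma \ref{lem:burnside} for $E$, with $c=q^{\sum_td''_t(r'-d'_t)}$. This will finish the proof.

Put $H=\Hom(N'',N')$ and $H_t=\Hom(M''_t,M'_t)$. Let $\varphi$ act on $H$ by conjugation, so that $H_{t+m}=\varphi H_t$. The lattice $M_t$ is the sum of $M'_t$ and the graph over $M''_t$ of a unique class $f_t\in H/H_t$. Periodicity means $f_{t+m}=\varphi f_t$. The inclusions $pM_{t-1}\subset M_t\subset M_{t-1}$ mean that
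\[
f_t-f_{t-1}\in\Hom(M''_t,M'_{t-1})\cap\Hom(pM''_{t-1},M'_t).
\]
Choose bases of $M'_{t-1}$ and $M''_{t-1}$ in which $M'_t$ and $M''_t$ are diagonal. In these bases one sees that this intersection is $H_{t-1}+H_t$, and that $(H_{t-1}+H_t)/H_{t-1}$ has length $d''_t(r'-d'_t)$.

All slopes of $H$ are positive. So $O=\bigcap_{t\leq m}H_t$ is a $\varphi$-stable lattice, and $\varphi-1$ is bijective on $O$ and on $H$. Consequently the map
\[
\partial(f_0,\dots,f_{m-1})=(f_1-f_0,\ \dots,\ f_{m-1}-f_{m-2},\ \varphi f_0-f_{m-1})
\]
is bijective on $O^m$ and on $H^m$. We obtain an exact sequence of abelian groups
\[
0\to\bigoplus_{t=1}^mH_{t-1}/O\xrightarrow{\ \partial\ }\bigoplus_{t=1}^m(H_{t-1}+H_t)/O\to E\to0.
\]
The stabilizer of $(M'_t)$ and $(M''_t)$ in $J$ acts on this sequence through a finite group. Every $\psi\in J\varphi^s$ that fixes them acts on it too, and acts on the first two terms by $\sigma^s$-linear bijections. On a $W(k)$-module of length $a$, such a bijection has $q^a$ fixed points, and $\psi-1$ is surjective. Hence $\psi$ has exactly $c$ fixed points on $E$.
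\end{proof}

Let $c_{\bd\mu}$ be the number of filtrations of a finite $W(\F_q)$-module of type $\mu$ whose successive quotients are $\F_q^{d_1},\dots,\F_q^{d_m}$. Apply Lemma \ref{lem:burnside} to the map $(M_t)\mapsto M_0$. Each $\psi$ defines a $W(\F_q)$-structure on $M_0/\varphi M_0$. So Proposition \ref{prop:count} gives
\begin{equation}\label{eq:hall1}
A_{\nu,\bd}(q)=\sum_\mu c_{\bd\mu}\,\#\bM_\nu^\mu(\F_q).
\end{equation}
By \cite[III (3.4)]{Macdonald}, sending the module of type $\mu$ to $q^{-n(\mu)}P_\mu(x;q^{-1})$ is a ring homomorphism from the Hall algebra to symmetric polynomials. For $\mu=(1^d)$, the polynomial $P_\mu$ is the character of $\bigwedge^d$. Thus $\sum_\mu c_{\bd\mu}q^{-n(\mu)}P_\mu(x;q^{-1})$ is $q^{-b(\bd)}$ times the character of $\bigwedge^\bd$. By \eqref{eq:A},
\begin{equation}\label{eq:hall2}
A_{\nu,\bd}(q)=\sum_\mu c_{\bd\mu}\sum_{\lambda\in\Lambda_\nu}q^{n(\lambda)-n(\mu)}[x^\lambda]P_\mu(x;q^{-1}).
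\end{equation}
The matrix $(c_{\bd\mu})$ is unitriangular when $\bd$ runs over the conjugates of the partitions $\mu$. Comparing \eqref{eq:hall1} and \eqref{eq:hall2} proves Theorem \ref{thm:main}(c).

\section{Application to $p$-divisible groups and to rank $2$}\label{sec:app}

\begin{corollary}\label{cor:pdiv}
Let $c,d\geq1$. The isomorphism classes of isoclinic $p$-divisible groups of dimension $d$ and codimension $c$ form a projective variety $\bM_{c,d}$ over $\F_p$. It has no cohomology of odd degree, and
\[
\sum_i\dim H^{2i}(\bM_{c,d},\Q_l)\,y^i=\sum_{\substack{0\leq a_1\leq\dots\leq a_d\\ a_j\leq(j-1)c/d}}y^{a_1+\dots+a_d},
\]
where the $a_j$ are integers. The value of this polynomial at $q$ is $\#\bM_{c,d}(\F_q)$.
\end{corollary}
\begin{proof}
By Dieudonn\'e theory, this is the case $r=c+d$, $e=d$, $\mu=(1^d,0^c)$ of the Main Theorem. The weights of $V_\mu$ are the characteristic vectors $\lambda$ of the subsets $\{i_1<\dots<i_d\}$, each with multiplicity one. Put $a_j=i_j-j$. Then $n(\lambda)-n(\mu)=\sum_ja_j$. Condition \eqref{eq:Lambda} says that $j-1\geq(i_j-1)d/r$ for all $j$, that is, $a_j\leq(j-1)c/d$.
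\end{proof}

\begin{example}
For supersingular $p$-divisible groups we have $c=d=g$. The polynomial of Corollary \ref{cor:pdiv} is then the generating function of the partitions contained in the staircase $(g-1,\dots,1)$. It has degree $g(g-1)/2$, and its value at $1$ is $\frac1{g+1}\binom{2g}{g}$. For $g=2,3,4$ it equals
\[
1+y,\qquad 1+y+2y^2+y^3,\qquad 1+y+2y^2+3y^3+3y^4+3y^5+y^6.
\]
\end{example}

\begin{example}\label{ex:rank2}
Let $r=2$ and $\mu=(e,0)$ with $e>0$. The isomorphism numbers of these $F$-crystals are computed in \cite[Section 6]{Xiao}. We have
\[
P_\mu(x;t)=x_1^e+x_2^e+(1-t)\sum_{0<j<e}x_1^{e-j}x_2^j.
\]
So Theorem \ref{thm:main}(c) gives
\[
\#\bM_\nu^\mu(\F_q)=
\begin{cases}
1&\text{if }\nu=(e,0),\\
q^a-q^{a-1}&\text{if }\nu=(e-a,a)\text{ with }0<a<e/2,\\
q^{\lfloor e/2\rfloor}&\text{if }\nu=(e/2,e/2).
\end{cases}
\]
Take $\nu=(2,1)$. The projective variety $\bM_\nu$ has $q-1$ points over $\F_q$ with Hodge slopes $(3,0)$ and one with Hodge slopes $(2,1)$. So it has exactly $q$ points over every $\F_q$. In the trace formula, the contribution of $H^0$ must therefore be cancelled by cohomology of odd degree. Thus the hypothesis that $\nu$ is isoclinic cannot be dropped from Theorem \ref{thm:main}(b).
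\end{example}

\end{document}
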